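\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\so}{\mathcal{O}}
\newcommand{\sd}{\mathcal{D}}
\newcommand{\stt}{\mathcal{T}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Rp}{\mathbb{R}_{\mathrm{pro\acute{e}t}}}
\newcommand{\Rc}{\mathbb{R}_{\mathrm{pro\acute{e}t},c}}
\newcommand{\RH}{\mathrm{R}\mathcal{H}om}
\newcommand{\tw}[1]{\langle #1\rangle}
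\newcommand{\iso}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Duality for arbitrary rigid analytic varieties]{Duality for $p$-adic geometric pro-\'etale cohomology of arbitrary rigid analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colmez, Gilles and Nizio{\l} proved a Poincar\'e duality, in Topological Vector Spaces, for the $p$-adic geometric pro-\'etale cohomology of smooth partially proper rigid analytic varieties defined over a discretely valued field. We extend it to all separated rigid analytic varieties, affinoid and singular ones included, and to coefficients in any $\Q_p$-local system. For smooth morphisms we prove it over an arbitrary base and determine which complexes can replace $\Q_p$ as the target. For partially proper varieties we deduce a duality in the opposite direction, and we show that this one fails for the closed disc. The proof is a reduction to the projective line; it uses neither syntomic cohomology nor the Fargues-Fontaine curve.
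\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, $p$ is a prime and $C$ is a complete algebraically closed extension of $\Q_p$.

\subsection{The duality problem}
The $p$-adic pro-\'etale cohomology groups of a non-proper rigid analytic variety $X$ over $C$ mix $\Q_p$-vector spaces with $C$-vector spaces, and they satisfy no naive duality. Colmez, Gilles and Nizio{\l} recovered a duality by letting the base vary over perfectoid spaces. For $X$ of dimension $d$, they proved \cite[Th.\,1.7]{CGN} that
\begin{equation}\label{cgn}
\Rp(X,\Q_p)\simeq\RH_{\rm TVS}(\Rc(X,\Q_p(d))[2d],\Q_p).
\end{equation}
Their theorem has four hypotheses: $X$ is partially proper; $X$ is smooth; $X$ is defined over a discretely valued field $K$, with perfect residue field, such that $C=\widehat{\overline K}$; and the coefficients are constant.

The first hypothesis looks like the most serious one. It provides the Serre duality on which the proof rests. Moreover, if $X$ is the closed disc, the groups $H^1(X,\F_p)$ and $H^2_c(X,\F_p)$ are both infinite and discrete, which is not what one expects of objects in duality.

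\subsection{The main result}
We remove all four hypotheses.

\begin{theorem}\label{main}
Let $X$ be a separated rigid analytic variety over $C$ and let $L$ be a pro-\'etale $\Q_p$-local system on $X$.
\begin{enumerate}
\item If $X$ is smooth of pure dimension $d$, the cup product and the trace induce a quasi-isomorphism
$$\Rp(X,L^\vee)\iso\RH(\Rc(X,L(d))[2d],\Q_p).$$
\item In general, they induce a quasi-isomorphism
$$\Rp(X,L^\vee\otimes\omega_X)\iso\RH(\Rc(X,L),\Q_p).$$
\end{enumerate}
\end{theorem}
In this statement:
\begin{enumerate}
\item[(a)] $\Rp(X,L)$ is the functor $T\mapsto\R\Gamma_{\mathrm{pro\acute{e}t}}(X_T,L)$ on affinoid perfectoid spaces over $C$.
\item[(b)] $\Rc(X,L)$ is defined by Huber's recipe, as $T\mapsto\colim_U\R\Gamma(\overline U_T,j_!L)$. Here $U$ runs over the quasi-compact opens of $X$ and $j:U\to\overline U$ is the canonical compactification. For partially proper $X$ this agrees with the definition of \cite{CGN}.
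\item[(c)] $\omega_X$ is the dualizing complex. Modulo $p^n$ it is Zariski-constructible, and it is locally $i^!\Z/p^n(N)[2N]$, for a closed immersion $i$ into a smooth variety of dimension $N$.
\item[(d)] The internal Hom may be taken in $v$-sheaves, in Vector Spaces (VS's, i.e., $\Q_p$-sheaves on the big pro-\'etale site) or, if $C=\widehat{\overline K}$, in the Topological Vector Spaces (TVS's) of \cite{CN}.
\end{enumerate}
The local system need not have a lattice, and $X$ need not be taut.

We derive Theorem \ref{main} from a relative statement with more general coefficients. Call a complex $G$ of $v$-sheaves \emph{$\PP$-local} if it satisfies the projective bundle formula
$$G(\PP^1_T)\simeq G(T)\oplus G(-1)(T)[-2].$$
Call it \emph{admissible} if, in addition, it is bounded below and can be built, by countable limits and filtered colimits, from torsion complexes that are continuous in $T$ (Definition \ref{adm}). Examples are \'etale sheaves of $p$-power torsion, $\Z_p$- and $\Q_p$-local systems, $v$-vector bundles, and Banach-Colmez spaces.

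\begin{theorem}{\rm (Relative duality)}\label{main-rel}
Let $S$ be a spatial diamond over $\Q_p$ and let $f:X\to S$ be separated and smooth of dimension $d$. Then $f_!$ preserves admissible complexes and, for $F$ admissible on $X$ and $G$ admissible on $S$, the trace induces a quasi-isomorphism
$$f_*\RH(F,f^*G(d)[2d])\iso\RH(f_!F,G).$$
\end{theorem}
The inverse of this map is defined for every $G$. It is a quasi-isomorphism for all $f$ and all admissible $F$ if and only if $G$ is $\PP$-local (Corollary \ref{homology}).

\subsection{A Corollary}
Taking $G=\Ga$, we recover the differential forms on an affinoid from its compactly supported cohomology.

\begin{corollary}\label{forms}
Let $X$ be a smooth affinoid over $C$ of pure dimension $d$. For $i\geq0$,
$$\Ext^i_{\rm VS}(\Rc(X,\Q_p(d))[2d],\Ga)\simeq\Omega^i(X)(-i).$$
\end{corollary}

\subsection{Duality in the other direction}
It is suggested in \cite[Rem.\,1.6]{CGN} that there should also be a duality with the two cohomologies exchanged. The complex $\Rp(X,L)$ is the limit of the $\Rp(U,L)$, much as a Fr\'echet space is a limit of Banach spaces. Its continuous dual is therefore the colimit of their duals.

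\begin{theorem}\label{main-rev}
Let $X$ be a smooth separated variety over $C$ of pure dimension $d$ and let $L$ be a $\Q_p$-local system on $X$. The canonical map
$$\Rc(X,L^\vee(d))[2d]\to\colim_U\RH(\Rp(U,L),\Q_p)$$
is a quasi-isomorphism if $X$ is partially proper. It is not a quasi-isomorphism if $X$ is the closed unit disc and $L=\Q_p$.
\end{theorem}
So partial properness, superfluous in one direction, cannot be dropped in the other. We make no claim about the plain dual $\RH(\Rp(X,L),\Q_p)$ when $X$ is not quasi-compact.

\subsection{Strategy of the proof}
A smooth variety is locally \'etale over $(\PP^1)^d$. It is thus enough to treat $\PP^1$, provided we allow a class of coefficients stable under extension by zero and under push-forward. For $\PP^1$ and all $\PP$-local complexes, the duality is an adjunction whose counit comes from the projective bundle formula and whose unit is a Gysin map for the diagonal.

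It remains to see that extension by zero from a quasi-compact open subset preserves $\PP$-locality. This is what frees us from partial properness, and it is the reason for the notion of admissibility. We reduce it to a vanishing statement on Zariski-Riemann spaces, valid for $p$-torsion sheaves.

\subsection{Related work}
For smooth proper varieties and finite coefficients, duality is due to Zavyalov \cite{Zav1} and Mann \cite{Man}; Li, Reinecke and Zavyalov \cite{LRZ} treat general proper spaces. Pignon-Ywanne \cite{PY} has a mod $p$ duality for certain partially proper varieties.

Besides \cite{CGN}, the results closest to ours are the following. Li, Nizio{\l}, Reinecke and Zavyalov \cite{LNRZ} prove Theorem \ref{main} for proper $X$, and its relative form for smooth proper morphisms. Ansch\"utz, Le Bras and Mann \cite{ALBM} prove a duality with coefficients for smooth morphisms at the level of the Fargues-Fontaine curve; they descend it to $v$-sheaves for smooth partially proper varieties, using Hyodo-Kato theory. See also \cite{ALBRS} for the partially proper case. A Galois-equivariant analog of Corollary \ref{forms} for Stein varieties is in \cite{CGLN}.

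Several of our tools are borrowed. The deduction of duality from a trace and a class of the diagonal is used in \cite{Zav2}, \cite{LRZ}. The Gysin map of Section \ref{sec-line} is a special case of a construction of Tang \cite{Tan}, and Proposition \ref{line} is modeled on the ambidexterity theorem of Annala, Hoyois and Iwasa for motivic spectra \cite{AHI}. Section \ref{sec-fin} adapts arguments of Scholze \cite[Prop.\,14.7, Th.\,19.2]{Sch3}; compare also \cite{Heu}. Singularities are handled by resolution, as in \cite{LNRZ}.

\subsubsection*{Notation and conventions}
Varieties over $C$ are separated and of finite dimension, and we identify them with their diamonds. We fix a cut-off cardinal as in \cite[Sec.\,4]{Sch3}. All $v$-sheaves are small and lie over $\Spd\Q_p$. A \emph{geometric point} is a space $\Spa(C',C'^+)$ with $C'$ complete and algebraically closed and $C'^+$ an open bounded valuation subring.

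For a $v$-sheaf $Y$, we denote by $\sd(Y)$ the derived $\infty$-category of $\underline{\Z}_p$-modules on the $v$-site of $Y$, and we drop the underline. All functors are derived. We write $F(T)$ for $\R\Gamma(T,F)$ and $F\tw{n}$ for $F(n)[2n]$.

A map $g:Y'\to Y$ exhibits the $v$-topos of $Y'$ as a slice of that of $Y$. Hence $g^*$ has a left adjoint $g_\natural$, which is exact and satisfies the projection formula. The functors $g_\natural$, $g_*$, $\RH$, and all limits and colimits, commute with arbitrary base change. We set $\Z_p[Y']=g_\natural\Z_p$, so that $g_*g^*F=\RH(\Z_p[Y'],F)$. For an open immersion $j$ we write $j_!=j_\natural$.

A diagram is \emph{left bounded} if it is uniformly bounded below. If $g$ is qcqs, $g_*$ commutes with left bounded filtered colimits. Countable products are exact because the $v$-topos is replete \cite[Prop.\,3.1.9]{BS}.

\section{Admissible complexes}
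This section introduces our coefficients and their compactly supported cohomology.

\subsection{Finitary complexes}\label{sec-fin}
We say that $A\in\sd^+(Y)$ is \emph{finitary} if $A[1/p]=0$ and
\begin{equation}\label{cont}
\colim_iA(T_i)\iso A(\lim\nolimits_iT_i)
\end{equation}
for every cofiltered system $(T_i)$ of affinoid perfectoid spaces over $Y$.

Let $B$ be a bounded below complex of sheaves for the \emph{\'etale} topology on all affinoid perfectoid spaces over $Y$, and let $B_T$ be its restriction to the small \'etale site of $T$. If $T=\lim T_i$, with projections $u_i$, the \'etale topos of $T$ is the limit of the coherent \'etale topoi of the $T_i$ \cite[Prop.\,6.4]{Sch3}. Hence $B$ satisfies \eqref{cont} if and only if, for all such limits,
\begin{equation}\label{cont2}
\colim_iu_i^*B_{T_i}\iso B_T.
\end{equation}

\begin{lemma}\label{fin}
\begin{enumerate}
\item If $B$ satisfies \eqref{cont2}, it has the same sections as its $v$-sheafification.
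\item Finitary complexes are stable under $g^*$, under $g_*$ for $g$ qcqs, and under $j_!$ for an open immersion $j:U\to Y$. If $A$ is finitary on $U$ and $T\to Y$ is a geometric point not factoring through $U$, then $(j_!A)(T)=0$.
\item If $A$ is finitary, a class in $H^n(T,A)$ that vanishes on all geometric points of $T$ vanishes on an \'etale covering of $T$. In particular, a map of finitary complexes is a quasi-isomorphism if it is one on geometric points.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $B$ is bounded below, it suffices to prove \v{C}ech descent for a surjection $T'\to T$ of affinoid perfectoid spaces. After tilting, embed $T'$ as a Zariski closed subspace of an infinite-dimensional perfectoid ball over $T$. This writes $T'=\lim T_i$, where the $T_i$ are rational subsets of finite-dimensional perfectoid balls over $T$, and each $T_i\to T$ is surjective.

An affinoid of finite type that surjects onto a geometric point has a section \cite[Lemma 9.5]{Sch3}. So $T_i\to T$ has a section over each strict localization of $T$. After a small perturbation of its coordinates, this section extends to an \'etale neighborhood. Thus $T_i\to T$ has sections \'etale locally, and $B$ satisfies descent for it. We conclude by \eqref{cont}, as left bounded filtered colimits commute with totalizations.

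(2) The case of $g^*$ is clear. For $g:Y'\to Y$ qcqs, we may assume that the system $(T_i)$ has a final object $T_0$. Choose a hypercovering $V_\bullet$ of $Y'\times_YT_0$ by affinoid perfectoid spaces. Then $(g_*A)(T_i)$ is the totalization of $A(V_\bullet\times_{T_0}T_i)$, and we pass to the colimit.

For $j_!$, let $B$ be the extension by zero of $A$ in the \'etale topology. Each $B_T$ is an extension by zero on the small \'etale site. This operation commutes with pull-backs and colimits, so $B$ inherits \eqref{cont2} from $A$. By (1), $(j_!A)(T)=B(T)$. If $T$ is a geometric point, this is the stalk of $B_T$ at the closed point.

(3) A strict localization is the limit of the affinoid \'etale neighborhoods.
\end{proof}

\begin{lemma}\label{vanish}
Let $T$ be a geometric point, $Y\to T$ a proper map, and $A$ a finitary complex on $Y$. Assume that $A(T')=0$ for every geometric point $T'\to Y$ that surjects onto $T$. Then $A(Y)=0$.
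\end{lemma}
\begin{proof}
Write $T=\Spa(C',C'^+)$. A surjection onto $Y$ from a strictly totally disconnected space $\Spa(R,R^+)$ extends to the canonical compactification $\Spa(R,R^+_0)$ over $T$, where $R_0^+$ is the integral closure of $C'^++R^{\circ\circ}$ \cite[Sec.\,18]{Sch3}. Fiber products of proper spaces are proper, so $Y$ has a hypercovering by such compactifications. We may thus assume that $Y$ is one of them.

By \eqref{cont}, the stalks of the push-forward of $A$ to the profinite set $\pi_0(Y)$ are the values of $A$ on the connected components. So we may assume that $R$ is an algebraically closed field. Let $k'\subset k''$ be the residue fields of $C'\subset R$, and let $V\subset k'$ be the image of $C'^+$. Then $|Y|$ is the Zariski-Riemann space of valuation rings of $k''$ containing $V$, and $|T|$ is the corresponding space for $k'$. The push-forward of $A$ to $|Y|$ is bounded below and has torsion cohomology sheaves. By \eqref{cont} and the hypothesis, their stalks vanish above the closed point of $|T|$. For algebraically closed $k'\subset k''$, a torsion sheaf with this property has no cohomology \cite[Lemma 19.4]{Sch3}; there is no restriction on the order of the torsion.
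\end{proof}

\subsection{Tame complexes}
We now pass to limits and colimits.

\begin{lemma}\label{prod}
If $j:U\to Y$ is a quasi-compact open immersion, $j_!$ commutes with countable products.
\end{lemma}
\begin{proof}
Both operations are exact, so we may consider a family of sheaves $A_n$. Let $T\to Y$ be strictly totally disconnected, let $Z=|T|\setminus|U_T|$, and let $\widetilde Z$ be the union of the connected components of $T$ that meet $Z$. Then $\widetilde Z$ is an affinoid perfectoid space, each of its points generalizes a point of $Z$, and $\{U_T,\widetilde Z\}$ is a $v$-covering of $T$.

For a section $s$ of $j_!A_n$ over $T$, there is a finite affinoid $v$-covering of $T$ each member of which maps to $U$ or kills $s$. The members that kill $s$ cover $Z$, hence $\widetilde Z$, because maps of perfectoid spaces are generalizing. So $s$ vanishes on $\widetilde Z$. It follows that every section of $\prod_nj_!A_n$ over $T$ vanishes on $\widetilde Z$, and therefore lies in the subsheaf $j_!\prod_nA_n$.
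\end{proof}

For $Y$ qcqs, let $\stt(Y)\subset\sd^+(Y)$ be the smallest full stable subcategory that contains the finitary complexes and is closed under left bounded countable products and left bounded filtered colimits. For any $Y$, we call $F\in\sd^+(Y)$ \emph{tame} if $F|_T\in\stt(T)$ for every affinoid perfectoid $T$ over $Y$.

\begin{proposition}\label{tame}
\begin{enumerate}
\item Tameness is a $v$-local condition on $\sd^+(Y)$. It is stable under $g^*$, under $g_*$ for $g$ qcqs, and under $j_!$ for $j$ a quasi-compact open immersion.
\item {\rm (Support property)} Let $g:Y'\to Y$ be proper and let $j:U\to Y$ be a quasi-compact open immersion. Denote their base changes by $g':U'\to U$ and $j':U'\to Y'$. For $F$ tame on $U'$, we have $j_!g'_*F\iso g_*j'_!F$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Between qcqs spaces, the three functors preserve finitary complexes (Lemma \ref{fin}) and commute with the products and colimits in question (Lemma \ref{prod}). So they preserve $\stt$. Let $Y$ be qcqs, let $h:T\to Y$ be a surjection from an affinoid perfectoid space, with \v{C}ech nerve $h_\bullet$, and assume $h^*F\in\stt(T)$. Then $F$ is the totalization of $h_{\bullet*}h_\bullet^*F$, so $F\in\stt(Y)$. Hence tameness is $v$-local, and for $Y$ qcqs it is equivalent to lying in $\stt(Y)$. The stability claims follow by base change.

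(2) We may assume $Y$ affinoid perfectoid and then, by the above, $F$ finitary. Both sides are now finitary, and we evaluate them on a geometric point $T\to Y$. If it factors through $U$ there is nothing to prove. Otherwise the left side vanishes by Lemma \ref{fin}, and the right side vanishes by Lemma \ref{vanish} applied to $j'_!F$ on $Y'\times_YT$.
\end{proof}

\subsection{The projective bundle formula}
Let $q:\PP^1_Y\to Y$ be the projection. Let $c\in H^2(\PP^1_Y,\Z_p(1))$ be the first Chern class of $\so(1)$, defined by the Kummer sequence, and set
$$Q:=\fib\big((1,c):\Z_p[\PP^1_Y]\to\Z_p\oplus\Z_p\tw1\big)\in\sd(Y).$$

\begin{definition}\label{adm}
A complex $F\in\sd(Y)$ is \emph{$\PP$-local} if $\RH(Q,F)=0$, that is, if $(1,c):F\oplus F\tw{-1}\to q_*q^*F$ is a quasi-isomorphism. It is \emph{admissible} if it is $\PP$-local and tame.
\end{definition}

For $\PP$-local $F$, the projection onto the second summand defines a trace
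$$\tr_F:q_*q^*F\tw1\to F.$$
The functors $g^*$, $g_*$, and $\RH(A,-)$, for any $g$ and $A$, commute with $\RH(\Z_p[\PP^1],-)$ and with the map $(1,c)$. So they preserve $\PP$-local complexes and are compatible with $\tr$.

\begin{proposition}\label{examples}
Admissibility is a $v$-local condition on $\sd^+(Y)$. It is stable under cones, left bounded countable products and filtered colimits, and the functors of Proposition \ref{tame}(1). The following are admissible:
\begin{enumerate}
\item bounded below \'etale complexes with $p$-power torsion cohomology;
\item $\Z_p$-local systems and $\Q_p$-local systems;
\item $v$-vector bundles and Banach-Colmez spaces.
\end{enumerate}
\end{proposition}
\begin{proof}
Among the general claims, only the $\PP$-locality of $j_!F$ needs an argument. By the support property, $q_*q^*j_!F\simeq j_!q_*q^*F$. So, for $j_!F$, the map $(1,c)$ is a map between extensions by zero, and it is a quasi-isomorphism on $U$.

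(1) Such a complex $A$ satisfies \eqref{cont2}, so it is finitary. By d\'evissage we may assume that it is a sheaf of $\F_p$-vector spaces, and by Lemma \ref{fin} it suffices to check the formula on a geometric point $T=\Spa(C',C'^+)$. The constant sheaf with value $A(T)$ maps to $A|_T$, isomorphically at the closed point. Applying Lemma \ref{vanish} to the cone, on $T$ and on $\PP^1_T$, we reduce to constant $A$, and then to $A=\F_p$. By \cite[Th.\,3.7.2]{Hub}, $\R\Gamma(\PP^1_T,\F_p)$ is the \'etale cohomology of the scheme $\PP^1_{C'}$, which has basis $1,c$.

(2) This follows from (1), since $\Z_p=\lim\Z/p^n$ and $\Q_p=\Z_p[1/p]$.

(3) It suffices to treat $\Ga=(\lim\so^+/p^n)[1/p]$ over $\Spa C$. The sheaf $\so^+/p$ satisfies \eqref{cont2}, so $\Ga$ is tame. On a geometric point $T=\Spa(C',C'^+)$, the map $\R\Gamma(\PP^1_T,\F_p)\otimes C'^+/p\to\R\Gamma(\PP^1_T,\so^+/p)$ is an almost isomorphism \cite[Th.\,5.1]{Sch1}. By Lemma \ref{fin}(3), the cone of $(1,c)$ for $\so^+/p$ has cohomology sheaves killed by the maximal ideal $\mathfrak m$ of $\so_C$. As $\mathfrak m^2=\mathfrak m$, the same holds for $\so^+/p^n$ and for their limit. This cone vanishes after inverting $p$.
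\end{proof}

\subsection{Compactly supported cohomology}
Let $S$ be a spatial diamond and let $f:X\to S$ be a separated map from a locally spatial diamond. Assume that $X$ is open in its canonical compactification $\bar f:\overline X\to S$. This holds for varieties over $C$ and for the smooth maps of Section \ref{sec-smooth} \cite[Prop.\,22.3]{Sch3}.

For a quasi-compact open $U\subset X$, let $k_U:U\to X$, $j_U:U\to\overline X$, and $f_U:U\to S$ be the natural maps, and set $F_U=k_{U!}k_U^*F$. We define
$$f_!F:=\colim_U\bar f_*j_{U!}k_U^*F.$$
This commutes with base change in $S$, and $f_!F=\colim_Uf_!F_U$. If $X$ is quasi-compact, $\bar f$ is proper and $f_!=\bar f_*j_{X!}$.

There is a natural map $m:f_!F\otimes G\to f_!(F\otimes f^*G)$. Together with evaluation, it turns any map $t:f_!\omega\to G$ into a \emph{duality map}
\begin{equation}\label{dualmap}
f_*\RH(F,\omega)\to\RH(f_!F,G).
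\end{equation}
On sections over an affinoid perfectoid $T\to S$, this is $\phi\mapsto t\circ f_!\phi$, formed after base change to $T$.

\begin{lemma}\label{shriek}
The functor $f_!$ preserves admissible complexes. On admissible complexes:
\begin{enumerate}
\item $f_!k_{U!}\simeq f_{U!}$ for a quasi-compact open $U\subset X$.
\item $f_!h_*\simeq(fh)_!$ for a proper map $h:Y\to X$, where $Y\to S$ is also as above.
\item If $f$ is proper and $e:U\to X$ is quasi-compact, separated and \'etale, then $e_\natural$ preserves admissibility and $f_*e_\natural\simeq(fe)_!$.
\end{enumerate}
These identifications are compatible with base change, with $m$, and with shrinking $U$.
\end{lemma}
\begin{proof}
Claim (1) is the support property for the proper map $\overline U\to\overline X$ and the open subset $U$. By Proposition \ref{examples}, the functors $f_{U!}$ preserve admissibility, hence so does $f_!$.

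For (2), let $V=h^{-1}(U)$. The map $\overline V\to\overline U$ is proper, and by the valuative criterion for $h$ the preimage of $U$ is $V$. Apply the support property and take the colimit over $U$.

For (3), since $f$ is proper, $j:U\to\overline U$ is also the canonical compactification over $X$. Let $\bar e:\overline U\to X$ extend $e$. The diagonal is open and closed in $U\times_X\overline U$, so $F$ is a direct summand of $e^*\bar e_*j_!F$. This gives a map $e_\natural F\to\bar e_*j_!F$ with the stated compatibilities, and it suffices to show that it is a quasi-isomorphism. After base change to a strictly totally disconnected $T\to X$, the space $U$ becomes a finite disjoint union of quasi-compact opens of $T$. So we may assume that $e$ is an open immersion, and then the claim is the support property for $\bar e$.
\end{proof}

\section{Poincar\'e duality on the projective line}\label{sec-line}
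In this section we work with all $\PP$-local complexes; tameness plays no role.

\subsection{The Gysin map}
We need excision for modifications.

\begin{lemma}\label{excision}
Let $h:W\to Y$ be a proper map of rigid analytic spaces which is an isomorphism outside a Zariski closed $Z\subset Y$, and let $E=h^{-1}(Z)$. The following sequence of $v$-sheaves on $Y$ is exact:
$$0\to\Z_p[E]\to\Z_p[W]\oplus\Z_p[Z]\to\Z_p[Y]\to0.$$
\end{lemma}
\begin{proof}
The maps $W\sqcup Z\to Y$ and $W\sqcup(E\times_ZE)\to W\times_YW$ are quasi-compact and surjective on points, hence $v$-coverings \cite[Lemma 12.11]{Sch3}. So $Y$ is the push-out of $W\leftarrow E\to Z$ in $v$-sheaves. The functor $\Z_p[-]$ preserves push-outs and injections.
\end{proof}

Let $\Sigma=\PP^1\times\PP^1$ over $\Q_p$, with projections $p_1,p_2$ and diagonal $\Delta$. Let $\epsilon:\Z_p[\Delta]\to\Z_p$ be the natural map in $\sd(\Sigma)$. The next lemma says that, as far as $\PP$-local complexes can see, the class of the diagonal factors through $\epsilon$.

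\begin{lemma}\label{roof}
There are maps $\delta:J\to\Z_p$ and $\gamma:J\to\Z_p[\Delta]\tw1$ in $\sd(\Sigma)$ such that the cone of $\delta$ is $Q$ and $\epsilon\circ\gamma=c_1(\so(\Delta))\circ\delta$.
\end{lemma}
\begin{proof}
Let $W$ be the blow-up of $\Sigma\times\PP^1$ along $\Delta\times\{0\}$, with exceptional divisor $E$. Let $\Sigma_0$, $\Sigma_\infty$, $\Delta'$ be the strict transforms of $\Sigma\times\{0\}$, $\Sigma\times\{\infty\}$, $\Delta\times\PP^1$. Consider the following sheaves on $\Sigma$, where $0$ and $\infty$ denote sections of $\PP^1_\Sigma$:
$$M_0=\Z_p[E]/\Z_p[E\cap\Sigma_0],\quad M_1=\Z_p[W]/\Z_p[\Sigma_0],\quad M_2=\Z_p[\PP^1_\Sigma]/\Z_p[0\sqcup\infty].$$
Lemma \ref{excision} identifies $M_1/M_0$ with $M:=\Z_p[\PP^1_\Sigma]/\Z_p[\{0\}]$. Since $\Z_p[\Sigma_\infty]=\Z_p$, we get an exact sequence
$$0\to M_0\oplus\Z_p\to M_1\to M_2\to0.$$
Let $(\partial,\delta_0):M_2[-1]\to M_0\oplus\Z_p$ be its boundary map. Then $\delta_0$ is the boundary map of $0\to\Z_p\to M\to M_2\to0$.

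The divisor $\Delta'$ is disjoint from $\Sigma_0$, so $c_1(\so(\Delta'))$ factors through a map $a:M_1\to\Z_p\tw1$. The restriction of $a$ to $\Z_p[\Sigma_\infty]$ is $c_1(\so(\Delta))$. Since $E$ lies over $\Delta$, the sheaf $M_0$ is in the image of $\Delta_\natural$. By adjunction, the restriction of $a$ to $M_0$ is $\epsilon\circ b$ for some $b:M_0\to\Z_p[\Delta]\tw1$. Two consecutive maps of a triangle compose to zero, so
$$\epsilon\circ b\circ\partial+c_1(\so(\Delta))\circ\delta_0=0.$$

As $\so(1)$ is trivial at $0$ and $\infty$, the class $c$ factors through a map $\tilde c:M_2\to\Z_p\tw1$. Set $J=\fib(\tilde c)[-1]$. Let $\delta$ and $\gamma$ be the compositions of $J\to M_2[-1]$ with $\delta_0$ and with $-b\circ\partial$. They satisfy the required identity. The fiber of the composition $M\to M_2\to\Z_p\tw1$ is $Q$, so the octahedral axiom identifies the cone of $\delta$ with $Q$.
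\end{proof}

Let $H$ be a $\PP$-local complex on a $v$-sheaf over $\Sigma$, and write $\Delta$ also for the base change of the diagonal. The \emph{Gysin map} is
$$\gamma_H:\Delta_*\Delta^*H=\RH(\Z_p[\Delta],H)\xrightarrow{\gamma}\RH(J,H)\tw1\xleftarrow[\sim]{\delta}H\tw1.$$
It is natural in $H$ and commutes with base change. For $H=\Z_p$, it sends $1$ to $c_1(\so(\Delta))=p_1^*c+p_2^*c$.

Let $i\in\{1,2\}$, let $Y$ be a $v$-sheaf over $\PP^1$, and identify the base change of $p_i$ to $Y$ with $q:\PP^1_Y\to Y$. For $\PP$-local $A$ on $Y$, define
$$\theta^i_A:\ A=q_*\Delta_*\Delta^*q^*A\xrightarrow{q_*\gamma_{q^*A}}q_*q^*A\tw1\xrightarrow{\tr_A}A.$$

\begin{lemma}\label{theta}
The map $\theta^i_A$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
For $A=\Z_p$, the class $\gamma_{\Z_p}(1)$ is the sum of $c$ and a class pulled back from $Y$, so $\theta^i_{\Z_p}(1)=1$. In general, a class $x\in H^n(T,A)$ is a map $\Z_p[-n]\to A|_T$ of $\PP$-local complexes. Since $\theta^i$ is a natural transformation of exact functors and commutes with base change, $\theta^i_A(x)=x$.
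\end{proof}

\subsection{Duality}
Let $S$ be a $v$-sheaf and let $q_d:(\PP^1)^d_S\to S$ be the projection. Iterating the trace, we get $\tr_G:q_{d*}q_d^*G\tw d\to G$ for $\PP$-local $G$.

\begin{proposition}\label{line}
Let $F$ and $G$ be $\PP$-local complexes on $(\PP^1)^d_S$ and $S$, respectively. Then $\phi\mapsto\tr_G\circ q_{d*}\phi$ is a bijection
$$\alpha:\Hom(F,q_d^*G\tw d)\iso\Hom(q_{d*}F,G).$$
\end{proposition}
\begin{proof}
Push-forward and pull-back preserve $\PP$-locality, so by induction we may assume $d=1$. Define a map, natural in $F$, by
$$u_F:=p_{1*}\gamma_{p_2^*F}:\ F\to p_{1*}p_2^*F\tw1=q^*q_*F\tw1,$$
and set $\beta(\psi)=q^*\psi\tw1\circ u_F$ for $\psi:q_*F\to G$. Since $p_1^*q^*=p_2^*q^*$ and $\tr$ commutes with pull-back, we have
$$q^*\tr_G\circ u_{q^*G}=\theta^1_{q^*G}.$$
Since $q_*p_{1*}=q_*p_{2*}$ and $\tr$ commutes with push-forward, we have
$$\tr_{q_*F}\circ q_*u_F=q_*\theta^2_F.$$
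By naturality of $u$ and $\tr$, it follows that $\beta\alpha(\phi)=\theta^1_{q^*G\tw1}\circ\phi$ and $\alpha\beta(\psi)=\psi\circ q_*\theta^2_F$. By Lemma \ref{theta}, both $\beta\alpha$ and $\alpha\beta$ are bijective. Hence so is $\alpha$.
\end{proof}

\section{Poincar\'e duality for smooth morphisms}\label{sec-smooth}
We now prove Theorem \ref{main-rel}. Let $S$ be a spatial diamond and $f:X\to S$ a separated map from a locally spatial diamond. A \emph{chart} is a quasi-compact open $U\subset X$ with an \'etale $S$-map $e:U\to\A^d_S$. We assume that $f$ is \emph{smooth of dimension $d$}, meaning that $X$ is covered by charts. This holds for smooth morphisms of analytic adic spaces of pure relative dimension $d$.

\subsection{Local duality}
View a chart as a map $e:U\to(\PP^1)^d_S$. Let $F$ be admissible on $U$ and let $G$ be $\PP$-local on $S$. By Lemma \ref{shriek}, $e_\natural F$ is admissible and $f_{U!}F=q_{d*}e_\natural F$. So Proposition \ref{line} gives a bijection, natural in $F$ and $G$,
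\begin{equation}\label{local}
\Hom(F,f_U^*G\tw d)=\Hom(e_\natural F,q_d^*G\tw d)\iso\Hom(f_{U!}F,G).
\end{equation}
If $G$ is admissible, let $\tr^e_G:f_{U!}f_U^*G\tw d\to G$ be the image of the identity. Then \eqref{local} is $\phi\mapsto\tr^e_G\circ f_{U!}\phi$. The map $\tr^e_G$ is compatible with base change and with shrinking $U$.

To globalize, we will use the formula $F=\colim_UF_U$ and the Mayer-Vietoris triangles
\begin{equation}\label{MV}
F_{U\cap V}\to F_U\oplus F_V\to F_{U\cup V}.
\end{equation}
Every quasi-compact open is a finite union of charts, and a quasi-compact open of a chart is a chart. So we can argue by induction on the number of charts.

\subsection{The trace map}

\begin{lemma}\label{orient}
The map $\tr^e_{\Z_p}$ depends only on $U$, not on $e$.
\end{lemma}
\begin{proof}
Let $e,e'$ be two charts on $U$. By \eqref{local}, $\tr^{e'}_{\Z_p}=\tr^e_{\Z_p}\circ f_{U!}\lambda$ for a unique continuous function $\lambda=\lambda(e,e'):|U|\to\Z_p$. It is compatible with base change and with shrinking $U$, and $\lambda(e,e'')=\lambda(e,e')\lambda(e',e'')$.

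It suffices to show that $\lambda(x)=1$ at points $x$ of rank one. After base change we may assume that $S=\Spa(C',\so_{C'})$, with $C'$ algebraically closed, and that $x\in U(C')$. Then $U$ is a smooth rigid analytic variety and $e,e'$ are analytic maps \cite[Lemma 15.6]{Sch3}, \cite[Prop.\,10.2.3]{SW}.

Let $(e_t)$ be a family of charts on $U$ parametrized by a connected variety $Z$. Taking the affinoid opens of $Z$ as bases, we see that $t\mapsto\lambda(e,e_t)(x)$ is a continuous function $|Z|\to\Z_p$. Hence it is constant. Taking for $Z$ the group of affine transformations, we may assume that $e(x)=e'(x)=0$ and that $e,e'$ have the same differential at $x$. Shrinking $U$, we may assume that $e$ is the inclusion of a closed polydisc centered at $0$. Then $e_t(z)=t^{-1}e'(tz)$ defines a family of charts over the closed unit disc, with $e_0=e$ and $e_1=e'$. So $\lambda(x)=1$.
\end{proof}

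For a quasi-compact open $U$, set $\Phi(U)=\R\Hom(f_{U!}\Z_p\tw d,\Z_p)$. If $U$ is a chart, this is $\R\Gamma(U,\Z_p)$. By \eqref{MV}, all the $\Phi(U)$ lie in degrees $\geq0$ and $H^0\Phi$ is a sheaf. Moreover $\Hom(f_!\Z_p\tw d,\Z_p)=\lim_UH^0\Phi(U)$. By Lemma \ref{orient}, the local traces glue to a unique map
$$\Tr:f_!\Z_p\tw d\to\Z_p.$$
We extend it to other coefficients by a weak projection formula.

\begin{lemma}\label{proj}
Let $G$ be admissible and $H$ be $\PP$-local on $S$. Then $m:f_!\Z_p\otimes G\to f_!f^*G$ induces a quasi-isomorphism on $\R\Hom(-,H)$.
\end{lemma}
\begin{proof}
By \eqref{MV} we may assume that $X$ is a chart. Set $A=e_\natural\Z_p$. Both $A$ and $A\otimes q_d^*G=e_\natural f^*G$ are admissible, and $m$ is the map $q_{d*}A\otimes G\to q_{d*}(A\otimes q_d^*G)$. Proposition \ref{line}, applied twice, gives
\begin{align*}
\Hom(q_{d*}(A\otimes q_d^*G),H)&\simeq\Hom(A\otimes q_d^*G,q_d^*H\tw d)\\
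&=\Hom(A,q_d^*\RH(G,H)\tw d)\\
&\simeq\Hom(q_{d*}A,\RH(G,H))=\Hom(q_{d*}A\otimes G,H).
\end{align*}
This bijection is induced by $m$, because $\tr_{\RH(G,H)}=\RH(G,\tr_H)$.
\end{proof}

Thus, for admissible $G$, there is a unique map
$$\Tr_G:f_!f^*G\tw d\to G\quad\text{such that}\quad\Tr_G\circ m=\Tr\otimes G.$$
It is natural in $G$ and compatible with base change. Its restriction to a chart is $\tr^e_G$. Indeed, the decomposition of $q_{d*}q_d^*G$ is given by cup product with Chern classes, so $\tr^e_G\circ m=\tr^e_{\Z_p}\otimes G$, and Lemma \ref{proj} applies to the chart.

\subsection{Global duality}

\begin{proof}[Proof of Theorem \ref{main-rel}]
The first claim is in Lemma \ref{shriek}. For the second, consider the duality map \eqref{dualmap} attached to $\Tr_G$. Everything commutes with base change, so it suffices to show that
$$\R\Hom(F,f^*G\tw d)\to\R\Hom(f_!F,G),\quad\phi\mapsto\Tr_G\circ f_!\phi,$$
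is a quasi-isomorphism. Both sides are the limits of their values on the $F_U$. By \eqref{MV} we may assume that $F=F_U$ for a chart $U$. On cohomology groups, the map is then \eqref{local}.
\end{proof}

In other words, $f_!$ is left adjoint to $f^*\tw d$ on admissible complexes. The unit of this adjunction gives a natural map $\eta:f_\natural F\to f_!F\tw d$, from homology to compactly supported cohomology.

\begin{corollary}\label{homology}
For any $G\in\sd(S)$, the following are equivalent:
\begin{enumerate}
\item $G$ is $\PP$-local;
\item for every separated $f:X\to S$, smooth of some dimension $d$, and every admissible $F$ on $X$, the map $\eta$ induces a quasi-isomorphism
$$\RH(f_!F\tw d,G)\iso f_*\RH(F,f^*G).$$
\end{enumerate}
\end{corollary}
\begin{proof}
Assume (1). By base change, it suffices to treat $\R\Hom(\eta,G)$, and as above we may assume that $F=F_U$ for a chart $U$. The bijection \eqref{local} is natural in all $\PP$-local $G$. By the Yoneda Lemma, its inverse is induced by the preimage of the identity of $f_!F$. Since $f_!F$ is admissible, this preimage is the unit. This proves (2).

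Conversely, take $X=\PP^1_S$ and $F=\Z_p$. By what we have just shown, $\eta$ is the universal map from $\Z_p[\PP^1_S]$ to a $\PP$-local complex. So is $(1,c)$. Hence the fiber of $\eta$ is $Q$, and (2) gives $\RH(Q,G)=0$.
\end{proof}

\section{Poincar\'e duality for $p$-adic geometric pro-\'etale cohomology}
From now on $f:X\to\Spa C$ is a variety. We prove the remaining statements of the introduction.

\subsection{Singular varieties}

\begin{theorem}{\rm (Verdier duality)}\label{verdier}
\begin{enumerate}
\item For every affinoid perfectoid $T$ over $C$, the functor $f_{T!}$ on admissible complexes has a right adjoint $f_T^!$. It commutes with base change in $T$ and with inverting $p$. Consequently, for $F$ and $G$ admissible,
$$f_*\RH(F,f^!G)\iso\RH(f_!F,G).$$
\item The complex $\omega_X:=f^!\Z_p$ is derived $p$-complete, and $\omega_X/p^n$ is a bounded \'etale complex with Zariski-constructible cohomology.
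\item If $U\subset X$ is a quasi-compact open and $i:U\to M$ is a closed immersion into a smooth variety of pure dimension $N$, then $(\omega_X/p^n)|_U\simeq i^!\Z/p^n\tw N$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) For smooth $X$ this is Theorem \ref{main-rel}. In general we argue by induction on the dimension. We may assume $X$ reduced, as this does not change the diamond. Let $s:Z\to X$ be the singular locus. By \cite[Th.\,5.2.2]{Tem}, there is a proper map $h:W\to X$, with $W$ smooth, which is an isomorphism outside $Z$ and such that $E=h^{-1}(Z)$ is nowhere dense. Let $g:E\to X$ be the induced map.

Lemma \ref{excision} gives a natural triangle $F\to h_*h^*F\oplus s_*s^*F\to g_*g^*F$. By Lemma \ref{shriek}(2), it yields a triangle of functors
$$f_!\to(fh)_!h^*\oplus(fs)_!s^*\to(fg)_!g^*,$$
over every $T$ and compatibly with base change. Since $W$ is smooth and $Z,E$ have smaller dimension than $X$, the last two terms have right adjoints. Hence so does $f_!$: it is the cone in the triangle
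\begin{equation}\label{cone}
g_*(fg)^!\to h_*(fh)^!\oplus s_*(fs)^!\to f^!.
\end{equation}
The base change maps of the three right adjoints form a map of triangles. The first two terms commute with base change and with inverting $p$, hence so does $f^!$. The duality follows by evaluating \eqref{dualmap} on every $T$.

(2) Completeness follows from \eqref{cone} by induction. For the other claim, it suffices to show that the $v$-push-forward along a proper map $h:Y\to X$ preserves bounded Zariski-constructible complexes of $\F_p$-sheaves. By \cite[Th.\,1.6]{BH}, the \'etale push-forward preserves them, and it commutes with base change along maps of varieties and with extension of the ground field.

We compare the two push-forwards on a geometric point $T=\Spa(C',C'^+)\to X$, which is enough by Lemma \ref{fin}. Zariski-constructible sheaves are overconvergent, so neither value changes if we replace $C'^+$ by $\so_{C'}$. Then $T$ is a classical point of $X_{C'}$, and the two values agree by the quoted result.

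(3) By Lemma \ref{shriek}, $f_!k_{U!}\simeq f_{M!}i_*$, where $f_M$ is the structure map of $M$. So
$$\Hom(A,(\omega_X/p^n)|_U)\simeq\Hom(i_*A,\Z/p^n\tw N)$$
for admissible $A$. If $A$ is \'etale, then $i_*A$ is the \'etale push-forward, as one checks on geometric points. The claim follows from (2) and the Yoneda Lemma.
\end{proof}

\subsection{Descent to VS's and TVS's}

\begin{proof}[Proof of Theorem \ref{main}]
($\bullet$) {\em $v$-sheaves.} For bounded below \'etale complexes, the \'etale, pro-\'etale and $v$-cohomologies agree \cite[Prop.\,14.7, Prop.\,14.8]{Sch3}. By passing to the limit, inverting $p$, and localizing, the last two also agree for $L$ and for $L^\vee\otimes\omega_X$. So, as $v$-sheaves, $\Rp(X,-)=f_*$ and $\Rc(X,-)=f_!$. Claim (1) is Theorem \ref{main-rel} for $F=L\tw d$ and $G=\Q_p$. Claim (2) is Theorem \ref{verdier} for $F=L$ and $G=\Q_p$, because $f^!\Q_p=\omega_X[1/p]$.

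($\bullet$) {\em Vector Spaces.} Let $\mu$ be the projection from the $v$-site of $\Spa C$ to the big pro-\'etale site. The two sites have the same objects, so $\mu^*\mu_*A=A$ for bounded below $A$. By adjunction,
$$\mu_*\RH(A,B)\simeq\RH_{\rm VS}(\mu_*A,\mu_*B)$$
for complexes of $\Q_p$-sheaves $A,B$, with $A$ bounded below. For such complexes, it makes no difference whether Hom is taken over $\Z_p$ or over $\Q_p$. As $\mu_*\Q_p=\Q_p$, the duality holds in VS's.

($\bullet$) {\em Topological Vector Spaces.} The TVS-versions of our complexes are their images under the canonical functor $\R\pi_*$ from VS's to TVS's (cf.\ \cite[Prop.\,6.2]{CGN}). Their values are solid, since those of finitary complexes are discrete and solidity is stable under limits and colimits. The functor $\R\pi_*$ commutes with $\RH$ and sends $\Q_p$ to $\Q_p$ \cite[Th.\,1.1, Sec.\,2.1]{CN}. This finishes the proof.
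\end{proof}

\begin{remark}
Let us check that we recover \eqref{cgn}. If $X$ is partially proper, then $\overline X=X$, and the closure of a quasi-compact open $U$ lies in another quasi-compact open $U'$; we write $U\Subset U'$. Let $\Gamma_U$ be the functor of local cohomology with support in the closure of $U$. The compactly supported cohomology of \cite{CGN} is $\colim_Uf_*\Gamma_UL$. We have $\Gamma_UL_{U'}=\Gamma_UL$ if $U\Subset U'$, and $\Gamma_UL_{U'}=L_{U'}$ if $U'\subset U$. Computing $\colim_{U,U'}f_*\Gamma_UL_{U'}$ in both orders identifies it with $f_!L$.

By Theorem \ref{main}, every map $\Rc(X,\Q_p)\tw d\to\Q_p$ is our trace multiplied by an element of $H^0(X,\Q_p)$. So the two duality maps agree up to a nonzero scalar on each connected component.
\end{remark}

\begin{proof}[Proof of Corollary \ref{forms}]
We have $\mu_*\Ga=\Ga$ \cite[Prop.\,8.8]{Sch3}. By Theorem \ref{main-rel} for $F=\Q_p\tw d$ and $G=\Ga$, the left side is $H^i_{\mathrm{pro\acute{e}t}}(X,\widehat\so)$. The $i$-th direct image of $\widehat\so$ on the \'etale site is $\Omega^i_X(-i)$ \cite[Prop.\,3.23]{Sch2}, and $X$ is affinoid.
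\end{proof}

\subsection{Duality in the other direction}
The first half of Theorem \ref{main-rev} is the case $F=L$, $G=\Q_p$ of the following result, in which $X$ may be singular.

\begin{proposition}\label{reverse}
Let $X$ be partially proper and let $F$, $G$ be admissible on $X$ and $\Spa C$, respectively. The trace pairings on the quasi-compact opens $U\subset X$ induce a quasi-isomorphism
$$f_!\RH(F,f^!G)\iso\colim_U\RH(f_{U*}k_U^*F,G).$$
\end{proposition}
\begin{proof}
The complex $F^U:=k_{U*}k_U^*F$ is admissible and vanishes outside the closure of $U$. So $(F^U)_{U'}=F^U$ for $U\Subset U'$, and $f_!F^U=f_*F^U=f_{U*}k_U^*F$. Set $N=\RH(F,f^!G)$ and $N^U=\RH(F^U,f^!G)$. By Theorem \ref{verdier},
$$\RH(f_{U*}k_U^*F,G)\simeq f_*N^U.$$
Since $N^U$ and $N$ agree on $U$, there are natural maps $N_U\to N^U$. The map of the proposition is the colimit of their push-forwards.

Let $K^U$ be the cone of $N_U\to N^U$. It vanishes on $U$ and outside the closure of $U$. If $U\Subset U'$, then $K^U$ is an extension by zero from $U'$, while $K^{U'}$ vanishes on $U'$. So the transition map $K^U\to K^{U'}$ is zero, and $\colim_Uf_*K^U=0$.
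\end{proof}

The transition maps remain zero after applying $\mu_*$ and $\R\pi_*$. So the first half of Theorem \ref{main-rev} also holds in VS's and TVS's.

\subsection{Example: the closed disc}
We prove the second half of Theorem \ref{main-rev}. Let $j:X\to\PP^1$ be the disc $|z|\leq1$. Let $k:D\to\PP^1$ be the complement of its closure, an open unit disc with coordinate $w=1/z$. Let $T$ be the product of $\Spa C$ with the profinite set $\{1,2,\ldots,\infty\}$. By Proposition \ref{line}, the map of Theorem \ref{main-rev} induces on $H^0(T,-)$ the map
\begin{equation}\label{disc}
H^2(\PP^1_T,j_!\Q_p(1))\to\Hom_{\PP^1_T}(j_*\Q_p,\Q_p\tw1)
\end{equation}
given by the product $j_!\Q_p\otimes j_*\Q_p\to\Q_p$.

\begin{proposition}
The map \eqref{disc} is not surjective.
\end{proposition}
\begin{proof}
Set $I=\Z_p/k_!\Z_p$. Then $H^n_{\overline X}(M):=\Hom(I,M[n])$ is the cohomology of $\PP^1$ with support in $\overline X$. The map $I\to j_*\Z_p$ and the product give maps
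$$\rho:H^2(\PP^1,j_!M)\to H^2_{\overline X}(M),$$
natural in the sheaf $M$ and in the base. Modulo $p$, the map $I\to j_*\Z_p$ is a quasi-isomorphism. Indeed, both sides are finitary, they vanish on geometric points of $D$, and they take the value $\F_p$ on all other geometric points. Since $\Z_p$ is derived $p$-complete, we get $H^2_{\overline X}(\Z_p(1))=\Hom(j_*\Z_p,\Z_p\tw1)$ over any base.

The functions $u_n=1+w^n$ and $u_\infty=1$ define a unit $u$ on $D_T$. Let $y\in H^2_{\overline X}(\Z_p(1))$, over $T$, be the boundary of its Kummer class. By the above, $y$ defines an element of the target of \eqref{disc}. Assume that this element is in the image. As $\PP^1_T$ is qcqs, there are $N\geq0$ and $\xi\in H^2(\PP^1_T,j_!\Z_p(1))$ such that $\rho(\xi)=p^Ny$ in $H^2_{\overline X}(\Q_p(1))$.

Over $C$ we have $H^1_{\overline X}(\Q_p/\Z_p(1))=0$, because $D$ is connected and $H^1(\PP^1,\Q_p/\Z_p(1))=0$. So, at each point $n$ of $T$, the equality $\rho(\xi_n)=p^Ny_n$ holds already in $H^2_{\overline X}(\Z_p(1))$.

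The complex $q_*j_!\mu_{p^{N+1}}$ is finitary. Hence, for $n$ large, $\xi_n$ and $\xi_\infty$ have the same image in $H^2(\PP^1,j_!\mu_{p^{N+1}})$. As $y_\infty=0$, the class $p^Ny_n$ vanishes in $H^2_{\overline X}(\mu_{p^{N+1}})$. The boundary map from $H^1(D,\mu_{p^{N+1}})$ to this group is injective, so $u_n^{p^N}$ is a $p^{N+1}$-th power in $\so(D)$. The roots of unity in $\so(D)$ are constant, so $1+w^n$ is a $p$-th power in $\so(D)$. But $|\binom{1/p}{r}|\geq p^r$, so the series $(1+w^n)^{1/p}$ has radius of convergence less than $1$. This is a contradiction.
\end{proof}

\end{document}
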